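\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Calder\'on's commutator and the Hilbert transform]{Calder\'on's first commutator and the Hilbert transform have comparable norms in every Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Banach space $X$, every $1<p<\infty$ and every real Lipschitz function $A$, the norm of the commutator $[|D|,A]$ on $L^p(\R;X)$ lies between one and four times $\|A'\|_\infty$ times the norm of the Hilbert transform. For $p=2$ we find the best constant that can replace four. With larger constants, the upper bound extends to the higher commutators, to the Cauchy integral on Lipschitz graphs and to all antisymmetric Calder\'on--Zygmund operators.
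\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to determine the norm of Calder\'on's first commutator, up to a factor $4$, on every Lebesgue--Bochner space $L^p(\R;X)$ with $1<p<\infty$. The history of this operator and of its relatives can be found in \cite{MC} and \cite{Mu}.

Let $A$ be a real Lipschitz function on the line, let $a=A'$, and set
\[
C_1(f,a)(x)=p.v.\int_\R\frac{A(x)-A(y)}{(x-y)^2}f(y)\,dy .
\]
Calder\'on \cite{Ca} proved that
\begin{equation}\label{cal}
\|C_1(f,a)\|_p\le C_p\|a\|_\infty\|f\|_p,\qquad 1<p<\infty,
\end{equation}
and Muscalu \cite{Mu} gave a proof based on logarithmic bounds for shifted paraproducts. If $H$ is the Hilbert transform and $|D|=H\frac{d}{dx}$, then $C_1(\cdot,a)=\pi[|D|,A]$, and in particular $C_1(\cdot,1)=\pi H$. We will see that this example already accounts for the size of the general operator.

Let $X\ne\{0\}$ be a Banach space, regarded as a real one. Denote by $\hbar_{p,X}$ the norm of $H$ on $L^p(X)=L^p(\R;X)$. Denote by $\beta_{p,X}$ the UMD constant, which is the best $L^p$ constant for transforms of $X$-valued martingales by predictable signs. By the theorems of Burkholder and Bourgain, each of these numbers is bounded by a multiple of the square of the other \cite[Chapter 5]{HNVW}. When they are finite, Figiel's $T1$ theorem \cite{Fi} extends \eqref{cal} to $X$-valued functions. The quantitative versions known to us are quadratic in $\beta_{p,X}$ \cite[Chapter 12]{HNVW}, and so of order four in $\hbar_{p,X}$.

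Linear bounds are known for special operators: odd homogeneous convolution kernels (by the method of rotations), second order Riesz transforms \cite{GMS}, orthogonal martingale transforms \cite{OY} and the dyadic Hilbert transform \cite{DP}. The closest general result is that of Pott and Stoica \cite{PS}, who obtained a bound linear in $\beta_{p,X}$ for sufficiently smooth even kernels with $T1=0$. None of these covers $C_1$, which has an odd kernel, is not a convolution, and does not annihilate constants. Our main result is the following.

\begin{theorem}\label{main}
For every Banach space $X$, every $1<p<\infty$ and every real $a\in L^\infty(\R)$,
\begin{equation}\label{maineq}
\hbar_{p,X}\|a\|_\infty\le \frac1\pi\|C_1(\cdot,a)\|_{L^p(X)\to L^p(X)}\le 4\,\hbar_{p,X}\|a\|_\infty .
\end{equation}
\end{theorem}

For scalar functions, Pichorides' theorem \cite{Pi} then gives \eqref{cal} with $C_p=4\pi\cot\frac{\pi}{2\max(p,p')}$. For complex $a$ and $X$, one gets the upper bound with $8$ in place of $4$ by taking real and imaginary parts of $a$.

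When $p=2$ the factor $4$ can be replaced by the optimal one. Let $P$ be the even solution of
\begin{equation}\label{ode}
\tfrac12PP''-(P')^2=\frac{(P-aP')^2}{P^2-a^2},\qquad P(0)=1,\quad P'(0)=0,
\end{equation}
where $a$ is now a real variable. We will check that $P-aP'$ has a first positive zero $a_*$, and we put $\kappa=P(a_*)/a_*$. Numerically $\kappa\approx2.115$; this approximation plays no role in the proofs.

\begin{theorem}\label{sharp}
For $p=2$ and every Banach space $X$, the upper bound in \eqref{maineq} holds with $\kappa$ in place of $4$. No smaller constant has this property.
\end{theorem}

We do not determine the optimal factor for $p\neq2$. In the last section we show that, with larger constants, $\hbar_{p,X}$ also controls every antisymmetric Calder\'on--Zygmund operator, and all the higher commutators uniformly in their order.

The strategy is as follows. The boundedness of $H$ produces a Bellman function $B$ on $X\times X^*$, for which we have no formula. The expression $\rho B(z/\rho)$ corresponds to a change of measure with density $\rho$. If $\rho$ is an affine function of $a$, its Hessian contains exactly the terms by which the commutator differs from $H$, and two such densities suffice to recover the commutator. We transfer this pointwise information to the line by harmonic extension, a device used for commutators in \cite{Ca} and \cite{LS}.

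To describe the bilinear form that will be estimated, note first that the norms in \eqref{maineq} are the suprema of the corresponding norms over the finite dimensional subspaces of $X$. \emph{We therefore assume throughout that $X$ is finite dimensional.} Write $q=p'$, $\hbar=\hbar_{p,X}$ and $Z=X\times X^*$. For $z=(u,v)$ and $z'=(u',v')$ in $Z$ put
\[
\Omega(z,z')=\la u,v'\ra-\la u',v\ra,\qquad G(z)=\frac{\|u\|^p}{p}+\frac{\|v\|^q}{q}.
\]
If $F=(f,g)\in C_c^\infty(\R;Z)$, the antisymmetry of the kernel gives the absolutely convergent expression
\begin{equation}\label{form}
\Lambda(F,a):=\frac1\pi\int\la C_1(f,a),g\ra
=\frac1{2\pi}\iint\frac{A(x)-A(y)}{(x-y)^2}\,\Omega(F(y),F(x))\,dy\,dx .
\end{equation}
This equals $\int A\,\Omega(F,|D|F)$, and an integration by parts yields
\begin{equation}\label{adj}
\Lambda(F,a)=\int a\,W_F,\qquad W_F(x)=-\int_{-\infty}^x\Omega(F,|D|F).
\end{equation}
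Since $|D|$ is symmetric, $W_F\in C_c^\infty(\R)$. Thus, for the upper bounds, it is enough to consider $a\in C_c^\infty(\R)$ with $|a|<1$.

The lower bound in \eqref{maineq} is immediate. Replacing $A$ by $(A(x_0+\eps x)-A(x_0))/\eps$ does not change the operator norm. If $A$ is differentiable at $x_0$, the corresponding forms \eqref{form} tend to $a(x_0)\int\la Hf,g\ra$ as $\eps\to0$.

\section{Reduction to a pointwise inequality}

We write $D^2B[\xi]$ for the second derivative of $B$ in the direction $\xi$, and $\E_\theta$ for the average over $\theta\in[0,2\pi]$. For a point $m=(z,a)$ and vectors $e=(\xi,s)$, $e'=(\eta,t)$ of $Z\times\R$, define
\[
\omega_m(e,e')=a\,\Omega(\xi,\eta)+s\,\Omega(z,\eta)-t\,\Omega(z,\xi).
\]

\begin{definition}
A convex function $B:Z\to\R$ is of Hilbert type if, for all $z,\xi,\eta\in Z$,
\begin{equation}\label{circle}
\E_\theta B(z+\xi\cos\theta+\eta\sin\theta)\ge B(z)+\tfrac12|\Omega(\xi,\eta)|.
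\end{equation}
\end{definition}

Wherever such a function is smooth, Taylor's formula gives
\begin{equation}\label{hess}
D^2B[\xi]+D^2B[\eta]\ge2|\Omega(\xi,\eta)|.
\end{equation}

\begin{definition}
A continuous function $V:Z\times(-1,1)\to\R$ is of commutator type if, for all $e,e'\in Z\times\R$,
\begin{equation}\label{ctype}
D^2V(m)[e]+D^2V(m)[e']\ge2\,\omega_m(e,e')
\end{equation}
in the sense of distributions.
\end{definition}

Both conditions pass to locally uniform limits. They are also preserved by convolution with an even mollifier (on a slightly smaller domain in the second case), because $\omega_m$ is linear in $m$. The next proposition is proved in Appendix 1.

\begin{proposition}\label{exist}
Let $N$ be the supremum of $\frac1\pi\|C_1(\cdot,a)\|_{L^p(X)\to L^p(X)}$ over real $a$ with $\|a\|_\infty\le1$. There are a function $B$ of Hilbert type and a function $V$ of commutator type such that
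\[
0\le B(z)\le\hbar\,G(z),\qquad 0\le V(z,a)\le N\,G(z).
\]
If an invertible linear map $M$ of $Z$ multiplies both $G$ and $\Omega$ by the same number $c>0$, then $B(Mz)=cB(z)$ and $V(Mz,a)=cV(z,a)$.
\end{proposition}

Only $B$ is needed for the upper bounds; $V$ will serve to show that $\kappa$ is optimal. In the converse direction we have the following.

\begin{lemma}\label{green}
Let $V\ge0$ be of commutator type, with $V(0,a)=0$ for all $a$. Then
\[
\Lambda(F,a)\le\int_\R V(F(x),a(x))\,dx
\]
for all $F\in C_c^\infty(\R;Z)$ and all $a\in C_c^\infty(\R)$ with $|a|<1$.
\end{lemma}

\begin{proof}
Let $Y=(z,\alpha)$ be the Poisson extension of $(F,a)$ to the upper half plane. Its range lies in a compact subset of $Z\times(-1,1)$. Put
\[
w(x,y)=\int_{-\infty}^x\Omega(z,z_y)(x',y)\,dx'.
\]
By Cauchy--Schwarz and Plancherel, $w$ is bounded and continuous on the closed half plane, $w(\cdot,0)=W_F$, and $w\to0$ as $y\to\infty$. Since $z_{yy}=-z_{xx}$ and $\Omega$ is antisymmetric,
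\[
w_x=\Omega(z,z_y),\qquad w_y=-\Omega(z,z_x),\qquad \Delta w=2\,\Omega(z_x,z_y).
\]
Hence $\Delta(\alpha w)=2\,\omega_Y(Y_x,Y_y)$. If $V$ is smooth, then $\Delta V(Y)=D^2V[Y_x]+D^2V[Y_y]$, so $\Theta=V(Y)-\alpha w$ is subharmonic. By mollification the same is true for general $V$.

The function $\Theta$ is bounded and continuous, and its boundary values have compact support. Therefore
\[
-\pi y\,|\alpha(0,y)w(0,y)|\le\pi y\,\Theta(0,y)\le\int_\R\frac{y^2}{x^2+y^2}\,\Theta(x,0)\,dx .
\]
As $\alpha(0,y)=O(1/y)$, letting $y\to\infty$ gives $\int\Theta(x,0)\,dx\ge0$. By \eqref{adj}, this is the claim.
\end{proof}

The following theorem, which turns functions of the first type into functions of the second, is the main step.

\begin{theorem}\label{model}
Let $B$ be of Hilbert type.

{\rm(a)} With $\rho_\pm=1\pm a/2$, the function $\rho_+B(z/\rho_+)+\rho_-B(z/\rho_-)$ is of commutator type.

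{\rm(b)} Suppose that $B$ is homogeneous of degree $2$, and that $Q(a)>|a|$ solves the differential equation in \eqref{ode} on $(-1,1)$. Then $Q(a)B(z)$ is of commutator type.
\end{theorem}

Let us deduce the upper bounds, taking $B$ from Proposition \ref{exist}. Since $\rho\,G(z/\rho)$ decreases in $\rho$ and $\rho_\pm\ge\frac12$, the function in (a) lies between $0$ and $\hbar\,G(2z)$. Lemma \ref{green} then gives $\Lambda(F,a)\le\hbar$ whenever $\|f\|_p=\|g\|_q=\frac12$. This proves Theorem \ref{main}.

If $p=2$, then $B$ is homogeneous of degree $2$. The differential equation in \eqref{ode} is invariant under the rescaling $P\mapsto P_\lambda(a)=\lambda P(a/\lambda)$. By Lemma \ref{odelemma} below, $Q=P_{1/a_*}$ satisfies $|a|<Q\le\kappa$ on $(-1,1)$. Part (b) and Lemma \ref{green} give $\Lambda(F,a)\le\kappa\hbar\int G(F)$, which is the upper bound in Theorem \ref{sharp}.

\section{Proof of Theorem \ref{model}}

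Fix $m=(z,a)$, $e=(\xi,s)$ and $e'=(\eta,t)$, and abbreviate
\[
J=\Omega(\xi,\eta),\qquad K=s\,\Omega(z,\eta)-t\,\Omega(z,\xi),
\]
so that $\omega_m(e,e')=aJ+K$. For any real $\gamma$ we have $\Omega(\xi+\gamma sz,\eta+\gamma tz)=J+\gamma K$. Thus \eqref{hess} implies
\begin{equation}\label{key}
D^2B[\xi+\gamma sz]+D^2B[\eta+\gamma tz]\ge2|J+\gamma K|,
\end{equation}
where the Hessian may be evaluated at any point near which $B$ is smooth.

\subsection*{Part (a)}
By mollification we may assume that $B$ is smooth. Put $V_\pm=\rho_\pm B(z/\rho_\pm)$. Since $\rho_\pm$ is affine, differentiation gives
\[
D^2V_\pm[e]=\frac1{\rho_\pm}\,D^2B\Big(\frac z{\rho_\pm}\Big)\Big[\xi\mp\frac{sz}{2\rho_\pm}\Big].
\]
Using \eqref{key} with $\gamma=\mp1/(2\rho_\pm)$, we obtain
\[
D^2V_\pm[e]+D^2V_\pm[e']\ge\frac2{\rho_\pm^2}\Big|\rho_\pm J\mp\frac K2\Big|\ge2(1\mp a)\Big|\rho_\pm J\mp\frac K2\Big|.
\]
The last step holds because the three positive numbers $1\mp a,\rho_\pm,\rho_\pm$ have sum $3$, and hence product at most $1$. It remains to add the two inequalities and to use the identity
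\[
aJ+K=(1+a)\Big(\rho_-J+\frac K2\Big)-(1-a)\Big(\rho_+J-\frac K2\Big).
\]

\subsection*{Part (b)}
Here the regularization must preserve homogeneity. Average $B(Mz)$ against a smooth approximate identity on the Lie group of linear maps $M$ preserving $\Omega$. This symplectic group acts transitively on $Z\setminus\{0\}$, so the averages are smooth away from the origin. They are of Hilbert type, are homogeneous of degree $2$, and converge locally uniformly to $B$. We may therefore assume that $B$ is smooth off the origin. Then $V=Q(a)B(z)$ is locally $C^{1,1}$, and it suffices to check \eqref{ctype} for $z\neq0$.

Let $\eps$ be a random sign with mean $a/Q$, and set
\[
\gamma=\frac{Q'}Q+\frac{Q-aQ'}{Q^2-a^2}\Big(\eps-\frac aQ\Big).
\]
The variance of $\eps$ is $(Q^2-a^2)/Q^2$. Therefore
\[
\E\gamma=\frac{Q'}Q,\qquad \E\,\eps\gamma=\frac1Q,\qquad \E\gamma^2=\frac{Q''}{2Q},
\]
the last equality being the differential equation. By Euler's identity,
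\[
D^2B(z)[\xi+\gamma sz]=D^2B(z)[\xi]+2\gamma s\,\partial_\xi B(z)+2\gamma^2s^2B(z).
\]
Hence $D^2V[e]=Q\,\E\,D^2B[\xi+\gamma sz]$, and similarly for $e'$. Now \eqref{key} gives
\[
D^2V[e]+D^2V[e']\ge2Q\,\E\,\eps(J+\gamma K)=2(aJ+K),
\]
as required. \qed

\section{Appendix 1: Construction of the Bellman functions}

In this section we prove Proposition \ref{exist}. For the Hilbert transform it is a dual form of a known principle, due to Cole in the scalar case; see \cite{HKV}, see \cite{OY} for Banach spaces, and see \cite{BO} for a dual Bellman function in the classical setting. Our argument treats $H$ and $C_1$ together. It combines the rapid oscillations of Bourgain \cite{Bo} with the iteration used by Edgar \cite{Ed} for plurisubharmonic envelopes.

In the first case let $\mathcal O=Z\times\{1\}$ and $C=\hbar$. In the second let $\mathcal O=Z\times(-1,1)$ and $C=N$, which is finite by \eqref{cal}. A \emph{test map} is a map $Y=(F,a):\R\to\mathcal O$ with $F\in C_c^\infty$, and also with $a\in C_c^\infty$ in the second case. By Young's inequality, $\Lambda(Y)\le C\int G(F)$. A pair $(e,e')$ is \emph{allowed at} $m$ if the ellipse $m+e\cos\theta+e'\sin\theta$ lies in $\mathcal O$.

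\begin{lemma}\label{osc}
Let $Y$ be a test map, and let $e,e'\in C_c^\infty(\R;Z\times\R)$ be allowed at $Y(x)$ for every $x$. If $Y_n=Y+e\cos nx+e'\sin nx$, then
\[
\lim_{n\to\infty}\Lambda(Y_n)=\Lambda(Y)+\frac12\int\omega_Y(e,e').
\]
\end{lemma}

\begin{proof}
The bilinear symbol of $\frac1\pi C_1$ is $\mu(\sigma,\tau)=-i\int_0^1\sgn(\sigma+r\tau)\,dr$, where $\sigma$ and $\tau$ are the frequencies of $f$ and $a$ (compare \cite{Mu}). It is bounded, homogeneous of degree $0$ and continuous off the origin.

Evaluate $\Lambda$, extended trilinearly to complex functions, on $e^{ijnx}f_0$, $e^{iknx}g_0$, $e^{ilnx}a_0$. Here $f_0,g_0,a_0$ are smooth with compact support, and $j,k,l$ are integers, not all zero. By dominated convergence on the Fourier side, the limit as $n\to\infty$ is $\mu(j,l)\int a_0\la f_0,g_0\ra$ if $j+k+l=0$, and is zero otherwise. The same holds when $a_0\equiv1$ and $l=0$.

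Write $e=(\xi,s)$ and $e'=(\eta,t)$, with $\xi=(\xi_1,\xi_2)$ and $\eta=(\eta_1,\eta_2)$. In $Y_n-Y$, the coefficient of $\exp(\pm inx)$ is $(e\mp ie')/2$. Besides $\Lambda(Y)$, six terms survive in the limit. They correspond to $(j,l)=\pm(1,0),\pm(0,1),\pm(1,-1)$, where $\mu=\mp i$. These three pairs contribute one half of the integrals of
\[
a\,\Omega(\xi,\eta),\qquad \la f,s\eta_2-t\xi_2\ra,\qquad \la t\xi_1-s\eta_1,g\ra
\]
respectively, and the sum of these functions is $\omega_Y(e,e')$.
\end{proof}

Call a function $U$ on $\mathcal O$ \emph{good} if it is upper semicontinuous, $0\le U\le CG$, and $\Lambda(Y)\le\int U(Y)$ for all test maps. Thus $CG$ is good. For good $U$ define
\begin{align*}
\Phi(m,e,e')&=\E_\theta U(m+e\cos\theta+e'\sin\theta)-\tfrac12\omega_m(e,e'),\\
\mathcal TU(m)&=\inf\{\Phi(m,e,e'):(e,e')\text{ allowed at }m\}.
\end{align*}
Both functions are upper semicontinuous, and $\mathcal TU\le U$. We claim that $\mathcal TU$ is good.

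Fix a test map $Y$ and a compact interval $L$ containing the support of $F$. Let $e,e'$ be as in Lemma \ref{osc} and supported in $L$. Then
\[
\limsup_{n\to\infty}\int U(Y_n)\le\int_L\E_\theta U(Y+e\cos\theta+e'\sin\theta)\,dx.
\]
Indeed, for a continuous integrand in $(x,\theta)$ there is equality in the limit, and our integrand is a decreasing limit of continuous ones. Together with Lemma \ref{osc}, this gives
\begin{equation}\label{step}
\Lambda(Y)\le\int_L\Phi(Y,e,e')\,dx.
\end{equation}
Let $\psi>\mathcal TU(Y)$ be continuous on $L$. By semicontinuity and compactness, $L$ splits into finitely many closed intervals, on each of which some constant pair $(e,e')$ is allowed and satisfies $\Phi(Y,e,e')<\psi$. Multiply each pair by a smooth cutoff with values in $[0,1]$, supported inside its interval. The resulting pairs are allowed because $\mathcal O$ is convex, and $\Phi$ stays bounded. Letting the cutoffs exhaust their intervals in \eqref{step}, and then taking the infimum over $\psi$, we get
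\begin{equation}\label{step2}
\Lambda(Y)\le\int_L\mathcal TU(Y)\,dx.
\end{equation}

To see that $\mathcal TU(z_0,a_0)\ge0$, use \eqref{step2} with $L=[0,1]$ and $F=\chi z_0$, and with $a=\chi a_0$ in the second case. Here $\chi\in C_c^\infty(0,1)$ takes values in $[0,1]$ and equals $1$ on $[\eps,1-\eps]$. As $\Omega(z_0,z_0)=0$, we have $\Lambda(Y)=0$. Hence
\[
0\le(1-2\eps)\,\mathcal TU(z_0,a_0)+2\eps\,CG(z_0),
\]
and we let $\eps\to0$. This proves the claim.

The good functions $\mathcal T^n(CG)$ decrease to an upper semicontinuous function $U$ with $0\le U\le CG$. By monotone convergence,
\begin{equation}\label{fixed}
\E_\theta U(m+e\cos\theta+e'\sin\theta)\ge U(m)+\tfrac12\omega_m(e,e')
\end{equation}
for every allowed pair. This forces $U$ to be convex. Otherwise, on some segment, $U$ minus its affine interpolant would have a positive maximum, and \eqref{fixed} with $e'=0$ would fail at the last point where this maximum is attained. In particular $U$ is continuous.

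In the first case, \eqref{fixed} for $(e,\pm e')$ says that $B=U(\cdot,1)$ is of Hilbert type. In the second, mollification and Taylor's formula show that $V=U$ is of commutator type. Every step of the iteration respects the maps $M$ in the statement, so Proposition \ref{exist} follows. \qed

\section{Appendix 2: The constant $\kappa$}

We first verify that $\kappa$ is well defined.

\begin{lemma}\label{odelemma}
There is $a_*\in(0,\infty)$ such that the solution of \eqref{ode} exists on $[-a_*,a_*]$, and $P-aP'$ is positive inside this interval and zero at its ends. Moreover $\kappa=P'(a_*)>1$, and on this interval $P$ is convex and satisfies $\kappa|a|\le P\le\kappa a_*$.
\end{lemma}

\begin{proof}
Let $[0,a_*)$ be the maximal interval on which the solution exists with $P>a$ and $h:=P-aP'>0$. There $P''>0$, so $P\ge1$ and $P'\ge0$. With $\sigma=a/P$ we have $\sigma'=h/P^2>0$ and
\[
\frac{h'}h=-\frac{aP''}h\le-\frac{2ah}{P(P^2-a^2)}=\big(\log(1-\sigma^2)\big)'.
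\]
Thus $\sigma'\le h\le1-\sigma^2$, and so $\sigma\le\tanh a$.

Since $P/a$ decreases and $P'<P/a$, both $P/a$ and $P'$ stay bounded once $a$ is away from $0$. In that range $P''\ge2(P')^2/P\ge c/a$ for some $c>0$, which forces $a_*<\infty$. The same bounds show that the solution continues past $a_*$ with $P>a$. Hence $h(a_*)=0$, and the remaining assertions follow from the monotonicity of $P$ and $P/a$.
\end{proof}

It remains to prove the optimality in Theorem \ref{sharp}. Take $X=\R$ and $p=2$, so that $\hbar=1$, and suppose that $N<\kappa$. Choose $0<b<1<\vartheta$ with $\vartheta N<\kappa b$. By the dilation and rotation symmetries, the function in Proposition \ref{exist} has the form $V=\frac12R(a)(u^2+v^2)$ with $0\le R\le N$. After mollifying in $a$, we may assume that $R$ is smooth near $[-b,b]$.

Apply \eqref{ctype} at $(1,0,a)$ to $e=(r,0,s)$ and $e'=(0,\nu,0)$. This gives
\[
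Rr^2+2R'rs+\tfrac12R''s^2+R\nu^2\ge2(ar+s)\nu.
\]
Hence $R>0$, and optimizing in $\nu$ we find
\begin{equation}\label{quad}
R^2r^2+2RR'rs+\tfrac12RR''s^2\ge(ar+s)^2\qquad(r,s\in\R).
\end{equation}

Extend $P$ by $\kappa|a|$ for $|a|\ge a_*$, obtaining a $C^1$ function. The rescalings $P_\lambda=\lambda P(\cdot/\lambda)$ satisfy $P_\lambda\ge\max(\lambda,\kappa|a|)$ and $P_\lambda(0)=\lambda$. So there is a least $\lambda>0$ for which $Q:=P_\lambda\ge\vartheta R$ on $[-b,b]$. The two graphs touch at some $a_0$, and $|a_0|<b$ because $\vartheta N<\kappa b$.

If $|a_0|\ge\lambda a_*$, then $Q$ is affine on one side of $a_0$. Thus $R''(a_0)\le0$, which contradicts \eqref{quad} for $(r,s)=(0,1)$.

If $|a_0|<\lambda a_*$, then $Q=\vartheta R$, $Q'=\vartheta R'$ and $Q''\ge\vartheta R''$ at $a_0$. At this point, therefore, $Q$ satisfies \eqref{quad} with the right side multiplied by $\vartheta^2$. On the other hand, the differential equation gives
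\[
Q^2r^2+2QQ'rs+\tfrac12QQ''s^2-(ar+s)^2=\frac{\big((Q^2-a^2)r+(QQ'-a)s\big)^2}{Q^2-a^2}.
\]
This vanishes for $(r,s)=(a-QQ',Q^2-a^2)$, while $ar+s=Q(Q-aQ')\neq0$. We have again reached a contradiction, and Theorem \ref{sharp} is proved. \qed

\section{Generalizations}

The identity for $\Delta(\alpha w)$ in Lemma \ref{green} is specific to the first commutator. If one gives up explicit constants, however, the function $B$ and the change of measure can be used much more widely. By a Calder\'on--Zygmund operator we mean a bounded operator $T$ on real $L^2(\R^d)$ whose kernel satisfies the standard size and H\"older estimates, with any positive H\"older exponent. Its transpose is denoted by $T^t$.

\begin{theorem}\label{cz}
For every Calder\'on--Zygmund operator $T$, every Banach space $X$ and every $1<p<\infty$, the operator norms on $L^p(\R^d;X)$ satisfy
\[
\|T-T^t\|\le C_T\,\hbar_{p,X},\qquad \|T+T^t\|\le C_T\,\beta_{p,X}.
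\]
The constant $C_T$ depends only on $d$, the kernel estimates and the scalar $L^2$ norm of $T$.
\end{theorem}

The dependence on $X$ and $p$ cannot be improved, as shown by $H$ and by $R_1^2-R_2^2$ in the plane, whose norm is $\beta_{p,X}$ \cite{GMS}. The second inequality removes the smoothness and cancellation hypotheses from the theorem of Pott and Stoica \cite{PS}. We follow their scheme, which goes back to Treil \cite{Tr}, of estimating dyadic shifts with a Bellman function. The additional ingredients are Lemmas \ref{copies} and \ref{para}.

Write $\Omega_\pm(z,z')=\la u,v'\ra\pm\la u',v\ra$, $c_-=\hbar_{p,X}$ and $c_+=\beta_{p,X}$. For each sign there is a convex function $B$ with $0\le B\le c_\pm G$ such that
\begin{equation}\label{signs}
\E B(z+\eps_1\xi+\eps_2\eta)\ge B(z)+\tfrac12|\Omega_\pm(\xi,\eta)|,
\end{equation}
where $\eps_1,\eps_2$ are independent symmetric signs.

For $\Omega_-$, take $B$ from Proposition \ref{exist}. Given a uniform angle $\theta$, choose independent signs with means $\cos\theta$ and $\sin\theta$. Their unconditional law is uniform on $\{\pm1\}^2$, so \eqref{signs} follows from \eqref{circle} and Jensen's inequality.

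For $\Omega_+$, use the standard construction
\[
B(z)=\inf\Big\{c_+\E G(z_n)-\sum_{k=1}^n\E|\la u_k-u_{k-1},v_k-v_{k-1}\ra|\Big\},
\]
the infimum being over all finite dyadic martingales $z_k=(u_k,v_k)$ starting at $z$. The pairings in the sum are predictable, so $0\le B\le c_+G$. Concatenating martingales gives
\[
\tfrac12\big(B(z+\zeta)+B(z-\zeta)\big)\ge B(z)+\tfrac12|\Omega_+(\zeta,\zeta)|.
\]
Thus $B$ is convex, and averaging over $\zeta=\xi\pm\eta$ proves \eqref{signs}.

Until the end of the proof of Theorem \ref{cz}, we fix one of the two signs and write $\Omega$ and $c$ for $\Omega_\pm$ and $c_\pm$.

\begin{lemma}\label{copies}
Let $\zeta$ be a mean zero random vector in $Z$ taking finitely many values, and let $\zeta'$ be an independent copy. Then, for every $z\in Z$,
\[
\E|\Omega(\zeta,\zeta')|\le24\,\big(\E B(z+\zeta)-B(z)\big).
\]
\end{lemma}

\begin{proof}
Subtract from $B(z+\cdot)$ a supporting affine function at $0$. We obtain a convex $\phi\ge0$ with $\phi(0)=0$ which satisfies \eqref{signs}, and $\delta:=\E\phi(\zeta)=\E B(z+\zeta)-B(z)$. Let $\zeta$ take the values $\zeta_i$ with probabilities $p_i$. Put $s_{ij}=\sgn\Omega(\zeta_i,\zeta_j)$ and $\eta_i=\sum_jp_js_{ij}\zeta_j$, so that
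\[
\E|\Omega(\zeta,\zeta')|=\sum_ip_i\,\Omega(\zeta_i,\eta_i).
\]
Since $\zeta$ has mean zero, $\pm\frac12\eta_i=\sum_jp_j\frac{1\pm s_{ij}}2\zeta_j$. By convexity, $\phi(\pm\frac12\eta_i)\le\delta$. Now apply \eqref{signs} to $\phi$ at the point $\zeta_i/4$, with the vectors $\zeta_i/4$ and $\eta_i/4$:
\[
\frac1{32}|\Omega(\zeta_i,\eta_i)|\le\E\,\phi\Big(\frac12\cdot\frac{1+\eps_1}2\zeta_i+\frac12\cdot\frac{\eps_2\eta_i}2\Big)\le\frac14\phi(\zeta_i)+\frac12\delta.
\]
Averaging over $i$ finishes the proof.
\end{proof}

Fix a dyadic grid in $\R^d$ and $F=(f,g)\in C_c^\infty(\R^d;Z)$. Let $F_n$ be the conditional expectation of $F$ on the cubes of side $2^{-n}$, with the same notation for other functions on $\R^d$. In the next lemma the change of measure appears again. Implicit constants depend only on $d$.

\begin{lemma}\label{para}
The scalar martingale differences $W_n=\Omega(F_{n-1},F_n-F_{n-1})$ satisfy
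\[
\int\Big(\sum_nW_n^2\Big)^{1/2}\lesssim c\int G(F).
\]
\end{lemma}

\begin{proof}
We may restrict the sum to $n_0<n\le n_1$. Adjoin independent symmetric signs $\eps_n$; integrals are now taken over the product space. Let $\mathcal F_n$ be generated by the cubes of side $2^{-n}$ and the signs $\eps_k$ with $k\le n$, and let $\E_n$ be the corresponding conditional expectation. Put $\alpha=\sgn\sum\eps_nW_n$ and $\alpha_n=\E_n\alpha$, and let $r_n$ be the average of $\eps_n\alpha_n$ over the single sign $\eps_n$. By Khintchine's inequality and the bound $|W_n|\le2^d\,\E_{n-1}|W_n|$,
\begin{equation}\label{khin}
\int\Big(\sum_nW_n^2\Big)^{1/2}\lesssim\sum_n\int\alpha\,\eps_nW_n=\sum_n\int r_nW_n\lesssim\sum_n\int\E_{n-1}|r_n|\;\E_{n-1}|W_n|.
\end{equation}

Let $\rho_n=\rho_n^\pm=2\pm\alpha_n\in[1,3]$, and define
\[
U_n=\rho_nB(F_n/\rho_n),\qquad e_n=F_n-\frac{\rho_n}{\rho_{n-1}}F_{n-1}.
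\]
On an atom of $\mathcal F_{n-1}$, weight the conditional probability by $\rho_n/\rho_{n-1}$. Then $e_n/\rho_n=F_n/\rho_n-F_{n-1}/\rho_{n-1}$ has mean zero. Lemma \ref{copies}, applied to this vector at $z=F_{n-1}/\rho_{n-1}$, reads
\[
\E_{n-1}|\Omega(e_n,e_n')|\le24\,\rho_{n-1}\,\E_{n-1}(U_n-U_{n-1}),
\]
where $e_n'$ is a conditionally independent copy of $e_n$ for the unweighted measure. The average of $\eps_ne_n$ over $\eps_n$ is $\mp r_nF_{n-1}/\rho_{n-1}$. Jensen's inequality in the first argument of $\Omega$ therefore gives
\begin{equation}\label{tele}
\E_{n-1}|r_n|\;\E_{n-1}|\Omega(F_{n-1},e_n)|\le216\,\E_{n-1}(U_n-U_{n-1}).
\end{equation}
Finally, $\rho_{n-1}^+e_n^++\rho_{n-1}^-e_n^-=4(F_n-F_{n-1})$, so $|W_n|\le\sum_\pm|\Omega(F_{n-1},e_n^\pm)|$. By \eqref{tele}, the right side of \eqref{khin} is bounded by a telescoping sum, and hence by a multiple of $\sum_\pm\int U_{n_1}^\pm$. Since $\rho_n\ge1$, we have $\int U^\pm_{n_1}\le c\int G(F_{n_1})\le c\int G(F)$.
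\end{proof}

\begin{proof}[Proof of Theorem \ref{cz}]
We use Hyt\"onen's representation theorem \cite{Hy}. It says that, for some $\epsilon>0$ depending on the H\"older exponent, the bilinear form of $T$ on $C_c^\infty$ is an average over dyadic grids of the forms of the operators
\[
\Pi_b+\Pi_{b'}^t+C_T\sum_{i,j\ge0}2^{-\epsilon\max(i,j)}S^{ij}.
\]
Here $\|b\|_{BMO},\|b'\|_{BMO}\le C_T$ and $\Pi_bf=\sum_n(b_n-b_{n-1})f_{n-1}$. The kernel of the cancellative shift $S^{ij}$ is a sum over dyadic cubes $I$ of functions $k_I(x,y)$. Each $k_I$ is supported in $I\times I$, is $O(1/|I|)$, and has mean zero in each variable. It is also constant in each variable on the subcubes lying $\ell=1+\max(i,j)$ generations below $I$. As $X$ is finite dimensional, the representation applies coordinatewise to $F=(f,g)$.

The form of $S^{ij}\pm(S^{ij})^t$ equals
\[
\sum_I\iint k_I(x,y)\,\Omega(F(y),F(x))\,dy\,dx.
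\]
If $I$ has side $2^{-n}$, we may replace $F$ by $F_{n+\ell}-F_n$ in the corresponding term. By Lemma \ref{copies}, the sum is bounded in absolute value by a multiple of
\[
\sum_n\int\big(B(F_{n+\ell})-B(F_n)\big)\le\ell\int B(F)\le\ell\,c\int G(F).
\]
The factor $\ell$ is summable against $2^{-\epsilon\max(i,j)}$.

The form of $\Pi_b\pm\Pi_b^t$ equals $\sum_n\int(b_n-b_{n-1})W_n$. By Fefferman's dyadic $H^1$--$BMO$ inequality and Lemma \ref{para}, it is $O(\|b\|_{BMO}\,c\int G(F))$, and the same holds for $b'$. Taking $\|f\|_p=\|g\|_q=1$ completes the proof.
\end{proof}

By the theorem of Coifman, McIntosh and Meyer \cite{CMM}, Theorem \ref{cz} applies to the real and imaginary parts of the antisymmetric kernel $\big(x-y+i(A(x)-A(y))\big)^{-1}$. Thus \emph{the Cauchy integral on a graph with Lipschitz constant at most $M$ has norm at most $C(M)\,\hbar_{p,X}$ on $L^p(X)$.}

Hern\'andez, Mateu and Prat \cite{HMP} recently used a contour integral to deduce from \cite{CMM} that the higher commutators are bounded on scalar $L^2$ uniformly in their order. Their argument now gives an extension of Theorem \ref{main} to all orders.

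\begin{theorem}
Let $A$ be a real Lipschitz function, and let $C_n$ be the principal value operator with kernel $(A(x)-A(y))^n/(x-y)^{n+1}$. There is an absolute constant $C$ such that, for all $n\ge1$, all Banach spaces $X$ and all $1<p<\infty$,
\[
\pi\,\hbar_{p,X}\|A'\|_\infty^n\le\|C_n\|_{L^p(X)\to L^p(X)}\le C\,\hbar_{p,X}\|A'\|_\infty^n.
\]
\end{theorem}

\begin{proof}
We write all bilinear forms as absolutely convergent integrals, as in \eqref{form}. The lower bound then follows from the rescaling argument in the introduction. For the upper bound we may assume that $\|A'\|_\infty\le1$ and, by dominated convergence, that $A$ is smooth.

Let $d_\lambda$ be the distance from $\lambda\in\mathbb C$ to $[-1,1]$. By \cite[Section 6]{HMP}, there is a contour $\Gamma_n$ around $[-1,1]$ with two properties. The integral $\int_{\Gamma_n}|\lambda|^nd_\lambda^{-1}|d\lambda|$ is bounded by an absolute constant, and $[-1,1]$ subtends an angle at most $\pi-\arctan\frac12$ at each point of $\Gamma_n$. With $\gamma_\lambda(x)=\lambda x-A(x)$, Cauchy's formula shows that the kernel of $C_n$ is
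\[
\frac1{2\pi i}\int_{\Gamma_n}\frac{\lambda^n\,d\lambda}{\gamma_\lambda(x)-\gamma_\lambda(y)}.
\]
The angle condition means that, after a rotation, $\gamma_\lambda(x)=s(x)+i\varphi(s(x))$, where $s'\gtrsim d_\lambda$ and $\|\varphi'\|_\infty\lesssim1$. The change of variable $x\mapsto s(x)$ turns the form with kernel $(\gamma_\lambda(x)-\gamma_\lambda(y))^{-1}$ into the Cauchy form of the graph of $\varphi$, evaluated on $f/s'$ and $g/s'$. Its modulus is therefore at most an absolute constant times
\[
\hbar_{p,X}\|f/s'\|_{L^p(ds)}\|g/s'\|_{L^q(ds)}\lesssim\hbar_{p,X}\,d_\lambda^{-1}\|f\|_p\|g\|_q.
\]
Integration over $\Gamma_n$ gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BO} R. Ba\~nuelos and A. Os\c{e}kowski, \emph{A dual approach to $L^p$ estimates for orthogonal martingales satisfying the differential subordination}, arXiv:2611.00932.

\bibitem{Bo} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. 21 (1983), 163--168.

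\bibitem{Ca} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. 53 (1965), 1092--1099.

\bibitem{CMM} R. Coifman, A. McIntosh and Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. 116 (1982), 361--387.

\bibitem{DP} K. Domelevo and S. Petermichl, \emph{The dyadic and the continuous Hilbert transforms with values in Banach spaces}, Parts 1 and 2, arXiv preprints, 2022 and 2023.

\bibitem{Ed} G. A. Edgar, \emph{Complex martingale convergence}, in: Banach Spaces, Lecture Notes in Math. 1166, Springer, 1985.

\bibitem{Fi} T. Figiel, \emph{Singular integral operators: a martingale approach}, in: Geometry of Banach Spaces, London Math. Soc. Lecture Note Ser. 158, 1990.

\bibitem{GMS} S. Geiss, S. Montgomery-Smith and E. Saksman, \emph{On singular integral and martingale transforms}, Trans. Amer. Math. Soc. 362 (2010), 553--575.

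\bibitem{HMP} J. Hern\'andez, J. Mateu and L. Prat, \emph{Uniform $L^2$-bounds for the $n$-th Calder\'on commutator on Lipschitz graphs}, arXiv:2610.20489.

\bibitem{HKV} B. Hollenbeck, N. Kalton and I. Verbitsky, \emph{Best constants for some operators associated with the Fourier and Hilbert transforms}, Studia Math. 157 (2003), 237--278.

\bibitem{Hy} T. Hyt\"onen, \emph{Representation of singular integrals by dyadic operators, and the $A_2$ theorem}, Expo. Math. 35 (2017), 166--205.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach Spaces}, Vols. I and III, Springer, 2016 and 2023.

\bibitem{LS} E. Lenzmann and A. Schikorra, \emph{Sharp commutator estimates via harmonic extensions}, arXiv:1609.08547.

\bibitem{MC} Y. Meyer and R. Coifman, \emph{Wavelets: Calder\'on--Zygmund and Multilinear Operators}, Cambridge University Press, 1997.

\bibitem{Mu} C. Muscalu, \emph{Calder\'on commutators and the Cauchy integral on Lipschitz curves revisited I. First commutator and generalizations}, Rev. Mat. Iberoam. 30 (2014), 727--750.

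\bibitem{OY} A. Os\c{e}kowski and I. Yaroslavtsev, \emph{The Hilbert transform and orthogonal martingales in Banach spaces}, Int. Math. Res. Not. IMRN (2021).

\bibitem{Pi} S. K. Pichorides, \emph{On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov}, Studia Math. 44 (1972), 165--179.

\bibitem{PS} S. Pott and A. Stoica, \emph{Linear bounds for Calder\'on--Zygmund operators with even kernel on UMD spaces}, J. Funct. Anal. 266 (2014), 3303--3319.

\bibitem{Tr} S. Treil, \emph{Sharp $A_2$ estimates of Haar shifts via Bellman function}, in: Recent Trends in Analysis, Theta, Bucharest, 2013.

\end{thebibliography}

\end{document}
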